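\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{thrm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Aside}

\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\pr}{\mathrm{pr}}

\title{Closed integral affine manifolds are complete\\ in every rational direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
I prove a one-variable form of the Markus conjecture for integral affine manifolds. On the universal cover of a closed integral affine manifold, every non-constant affine function with rational slope is a trivial fibration over the real line, and so is a generic affine function. The conjecture itself is not settled here.

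This much completeness restricts the topology of the manifold, and it determines the Hodge cohomology of the associated analytic space over any non-Archimedean field. No hypothesis of polarisation or asphericity is needed.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Mac}, Macpherson identifies integral affine manifolds with a class of rigid analytic spaces over $\F_1(\!(t)\!)$, and suggests using the known geometry of the former to study the latter. Most of what is known concerns \emph{complete} manifolds, that is, quotients of affine space. The conjecture of Markus predicts that a closed affine manifold with parallel volume is complete. It would apply to every closed integral affine manifold.

The conjecture is known for nilpotent holonomy \cite{FGH} and for linear holonomy of discompacity one \cite{Car}. For quotients of domains it is also known when the holonomy is solvable or has linear part in a semisimple group of rank one \cite{DGH}.

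I neither prove nor disprove it, and the results below fall well short of doing so. The purpose of this paper is to isolate a part of completeness that holds for \emph{every} closed integral affine manifold, and to show that this part suffices for several conclusions one would otherwise draw from the conjecture.

\subsection*{Rational directions}

Let $B$ be a closed, connected affine $n$-manifold with linear holonomy in $\mathrm{GL}_n(\Z)$, and let $\Lambda$ be its local system of integral covectors. Completeness says that the developing map $\widetilde B\to\R^n$ is a diffeomorphism. One can test this against a single affine function at a time.

\begin{thrm}[\ref{FIB}]
Let $F$ be an affine function on $\widetilde B$ with non-zero rational slope. There is a diffeomorphism $\widetilde B\cong F^{-1}(0)\times\R$ that identifies $F$ with the second projection. The same holds for a dense $G_\delta$ set of real slopes.
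\end{thrm}

A complete manifold of dimension at least three is prime and covered by Euclidean space. Much of this survives.

\begin{thrm}[\ref{TOP}]
If $n\geq2$, then $\pi_1B$ has one end. If $n\geq3$, then in any connected sum decomposition of $B$ one summand is a homotopy sphere. If $n\leq 3$, or if $B$ is aspherical, then $\widetilde B$ is homeomorphic to $\R^n$.
\end{thrm}

\subsection*{Hodge cohomology}

Let $X$ be a rigid analytic space over $K$ glued by monomial maps over $B$ (\S\ref{MONO}). It need not be algebraic. Its functions are Laurent series, and the logarithm of the absolute value of a monomial has \emph{integral} slope. Thus the irrational directions, about which I can say little, play no role in its coherent cohomology.

\begin{thrm}[\ref{VANISH}, \ref{HODGE}]
Over any complete, non-trivially valued non-Archimedean field $K$,
\[ H^q(X,\Omega^p_X)\cong H^q\bigl(B,\textstyle\bigwedge^p\Lambda\otimes K\bigr), \]
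and the Hodge--de Rham spectral sequence degenerates. In characteristic zero, the deformations of $X$ are unobstructed, and its ring of polyvector field cohomology is the cohomology ring of the mirror symplectic manifold $T^*B/\Lambda$.
\end{thrm}

In \S\ref{FROB} I extend the first assertion, over Laurent series fields, to proper collages with a boundary at infinity. In \S\ref{CPLX} I prove its complex analogue.

\subsection{On earlier work}

The tools are classical. The fibration theorem is Hadamard's criterion combined with the discreteness of a lattice. In dimension three, corollary \ref{TOP} should be compared with Choi's decomposition theorem \cite{Choi}, and I claim no priority there.

The Hodge-theoretic formula is the one mirror symmetry predicts. The idea of computing coherent cohomology by Morse theory, one monomial at a time, is due to Kontsevich and Soibelman \cite{KS1}. When $\pi_2B=0$, the case $p=0$ over the Novikov field is closely related to Abouzaid's mirror theorem \cite{Ab}, applied to the zero section. Gross and Siebert \cite{GS} prove the corresponding formula for toric degenerations with suitable singularities. What I add is a direct proof for an arbitrary closed base and an arbitrary ground field. Section \ref{FROB} adapts the multiplication map argument for toric varieties \cite{BTLM,Fuj}, and \S\ref{CPLX} uses Witten's deformation \cite{Wit} in the way proposed by Fukaya \cite{Fuk}.

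\section{Rational directions}

Throughout, $B$ is a closed, connected manifold of dimension $n\geq1$, with transition maps in $\mathrm{GL}_n(\Z)\ltimes\R^n$. We fix a Riemannian metric on $B$, unrelated to the affine structure. Its pullback to any covering space is complete.

\subsection{The shortest covector}

Write $B'\subset T^*B$ for the set of non-zero integral covectors. It is a covering space of $B$, and it carries a tautological closed $1$-form $m$.

\begin{lemma}\label{SHORT}
There is a constant $c>0$ such that $|m|\geq c$ everywhere on $B'$.
\end{lemma}
\begin{proof}
In each affine chart $U$, the set $B'$ is $U\times(\Z^n\setminus0)$. It is therefore closed in $T^*B$. Its intersection with the unit disc bundle is compact and disjoint from the zero section.
\end{proof}

\subsection{The fibration}

Fix $o\in\widetilde B$. For $\xi\in T^*_o\widetilde B$, let $F_\xi$ be the affine function on $\widetilde B$ that vanishes at $o$ and has differential $\xi$ there. Put
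\[ \mu_\xi(r)=\min_{d(o,x)\leq r}|dF_\xi|_x,\qquad
\sh G=\Bigl\{\xi\ \Big|\ \int_0^\infty\mu_\xi(r)\,dr=\infty\Bigr\}. \]

\begin{thm}\label{FIB}
The set $\sh G$ is a dense $G_\delta$ containing every non-zero rational covector. For each $\xi\in\sh G$ there is a diffeomorphism $F_\xi^{-1}(0)\times\R\to\widetilde B$ under which $F_\xi$ is the second projection.
\end{thm}
\begin{proof}
Suppose that $N\xi$ is integral and non-zero for a positive integer $N$. The holonomy preserves $\Lambda$, so $N\,dF_\xi$ is integral at every point. By lemma \ref{SHORT}, $\mu_\xi\geq c/N$, and hence $\xi\in\sh G$.

Closed balls in $\widetilde B$ are compact, so for fixed $R$ the integral $\int_0^R\mu_\xi$ is continuous in $\xi$. Thus
\[ \sh G=\bigcap_{k\geq1}\bigcup_{R>0}\Bigl\{\xi\ \Big|\ \int_0^R\mu_\xi>k\Bigr\} \]
is a $G_\delta$. It is dense because the rational covectors are.

Now let $\xi\in\sh G$ and $F=F_\xi$. The vector field $v=\mathrm{grad}\,F/|dF|^2$ satisfies $v(F)=1$. Consider an integral curve of $\pm v$ that starts at distance $r_0$ from $o$. After arc length $\ell$ it lies within distance $r_0+\ell$ of $o$. The time taken to travel a length $L$ is therefore
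\[ \int_0^L|dF|\,d\ell\ \geq\ \int_{r_0}^{r_0+L}\mu_\xi(r)\,dr, \]
which tends to infinity with $L$. So the curve has bounded length in bounded time, and $v$ has a complete flow $\phi_s$.

The required map is $(x,s)\mapsto\phi_s(x)$. Its inverse is $y\mapsto(\phi_{-F(y)}(y),F(y))$.
\end{proof}

\begin{remark}
The constant $c/N$ deteriorates with the denominator, and this is where the argument stops short of the Markus conjecture. By Hadamard's theorem, completeness would follow from a lower bound on $|dF_\xi|$, uniform over real unit covectors $\xi$, on the preimage of each bounded subset of $\R^n$. Integrality gives no such bound directly.
\end{remark}

\subsection{Topological consequences}

I use two standard results. A product of two contractible open smooth manifolds of positive dimension is simply connected at infinity if its dimension is at least three, and diffeomorphic to Euclidean space if its dimension is at least five \cite{Sta}. A contractible open $4$-manifold that is simply connected at infinity is homeomorphic to $\R^4$ \cite{Fre}.

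\begin{cor}\label{TOP}
\begin{enumerate}
\item If $n\geq2$, then $\pi_1B$ has one end.
\item If $n\geq3$ and $B=B_1\#B_2$, then $B_1$ or $B_2$ is a homotopy sphere.
\item If $n\leq3$, then $\widetilde B$ is diffeomorphic to $\R^n$.
\item If $B$ is aspherical, then $\widetilde B$ is homeomorphic to $\R^n$, and diffeomorphic to it when $n\neq4$.
\end{enumerate}
\end{cor}
\begin{proof}
Write $\widetilde B\cong S\times\R$ as in theorem \ref{FIB}. Then $S$ is connected and simply connected. The developing map immerses it in a hyperplane of the same dimension, so $S$ is non-compact when $n\geq2$.

\emph{Ends.} For compact $A\subset S$, the complement of $A\times[-a,a]$ is the union of $S\times(a,\infty)$, $S\times(-\infty,-a)$ and the non-empty set $(S\setminus A)\times\R$. This union is connected. Hence $\widetilde B$ has one end, and so does $\pi_1B$.

\emph{Connected sums.} We have $\pi_1B=\pi_1B_1*\pi_1B_2$. A non-trivial free product has more than one end, so we may assume that $B_1$ is simply connected. The complement $B_1^\circ$ of a ball in $B_1$ then lifts to an embedded submanifold of $\widetilde B$.

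Any compact cycle in $S\times\R$ can be translated off any other, so all intersection numbers of cycles in $B_1^\circ$ vanish. For any field $k$ and $0<i<n$, we have $H_i(B_1^\circ,k)=H_i(B_1,k)$, and the intersection pairing of this group with $H_{n-i}(B_1,k)$ is perfect. These groups therefore vanish. Thus $B_1$ is a simply connected integral homology sphere, and hence a homotopy sphere.

\emph{Euclidean covers.} If $n\leq3$, then $S$ is a point, a line or a plane. If $B$ is aspherical, then $S$ is contractible, and the quoted results apply.
\end{proof}

\section{Coherent cohomology}

Let $K$ be a field complete for a non-trivial non-Archimedean absolute value.

\subsection{Monomial spaces}\label{MONO}

\begin{defn}
A \emph{monomial structure} on $B$ is an extension of locally constant sheaves of Abelian groups
\[ 1\to K^\times\to\sh M\to\Lambda\to0, \]
together with a homomorphism $\log|\cdot|$ from $\sh M$ to the sheaf of real affine functions. We require that it extend the usual map on $K^\times$, and that the differential of $\log|a|$ be the image of $a$ in $\Lambda$.
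\end{defn}

This is essentially a $K$-affine structure in the sense of \cite{KS2}. The base changes considered in \cite{Mac} are examples: one pushes $\Aff(B,H)$ out along a map $H\to K^\times$, $\lambda\mapsto t^{-\lambda}$, compatible with the absolute value.

The monomials with a given slope $m$, together with zero, form a $K$-line $\sh L_m$. By a \emph{polytope} I mean a compact subset of a convex affine chart cut out by finitely many inequalities $|a|\leq1$ with $a\in\sh M$. To a polytope $P$ one attaches the affinoid algebra
\[ K\{P\}=\Bigl\{\sum_{m\in\Lambda(P)}a_m\ \Big|\ a_m\in\sh L_m,\ \max_P|a_m|\to0\Bigr\}. \]

Cover $B$ by the interiors of finitely many polytopes $P_i$. Take them small enough that any collection with a common point lies in a single chart. Every non-empty intersection $P_\sigma$ is then a polytope. The spectra of the $K\{P_i\}$ glue to a smooth rigid analytic space $X$, as in \cite{KS2,Mac}.

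A local system $L$ of finite free $\Z$-modules on $B$ defines a vector bundle $\sh O_X\otimes L$. Logarithmic differentiation identifies
\[ \Omega^p_X=\sh O_X\otimes\textstyle\bigwedge^p\Lambda,\qquad \bigwedge^pT_X=\sh O_X\otimes\bigwedge^p\Lambda^\vee. \]

\begin{thm}\label{VANISH}
For every such $L$, the inclusion of constants induces an isomorphism
\[ H^q(B,L\otimes K)\ \tilde\rightarrow\ H^q(X,\sh O_X\otimes L). \]
\end{thm}

The next three subsections give the proof.

\subsection{The non-constant monomials}

By Tate's acyclicity theorem, the right-hand side is computed by the alternating \v Cech complex
\[ C^q=\bigoplus_{|\sigma|=q+1}K\{P_\sigma\}\otimes L(P_\sigma). \]
The differential preserves slopes. Hence $C=C_0\oplus C'$, where $C_0$ consists of the terms of slope zero and $C'$ of the series without constant term.

The complex $C_0$ is the \v Cech complex of $L\otimes K$ for a finite closed cover with convex intersections, so it computes the left-hand side. We must show that $C'$ is acyclic.

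The lines $\sh L_m$ form a local system $\sh L$ on $B'$. Put $\sh E=\sh L\otimes L$, and give $L\otimes K$ the maximum norm in a $\Z$-basis of $L$. This norm is independent of the basis. Each non-zero local section $e$ of $\sh E$ then has a norm function $|e|$, and
\begin{equation}\label{SLOPE} d\log|e|=m. \end{equation}

The lifts $P_{\sigma,m}$ of $P_\sigma$ to $B'$ are indexed by the non-zero slopes. They are exactly the intersections in the locally finite closed cover of $B'$ by the lifts of the $P_i$. An element of $C'$ is a family of sections $e_{\sigma,m}\in\sh E(P_{\sigma,m})$ whose maximum norms tend to zero. The largest of these norms makes $C'$ a complex of Banach spaces, with differential of norm at most one.

For $r>0$, let $C'_{<r}$ be the subcomplex of elements of norm less than $r$. Let $\sh E_{<r}\subset\sh E$ be the subsheaf of sections with $|e|<r$ at every point. Both are closed under addition, by the ultrametric inequality.

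\subsection{Moving uphill}

\begin{lemma}\label{HOMOTOPY}
Let $\sh Q$ be a sheaf on a locally compact Hausdorff space $Y$. Let $\Psi:Y\times[0,1]\to Y$ be a proper map with $\Psi_0=\mathrm{id}$. Suppose that $\theta:\Psi^*\sh Q\to\pr^*\sh Q$ restricts to the identity at time $0$. Then
\[ H^*_c(Y,\sh Q)\xrightarrow{\Psi_1^*}H^*_c(Y,\Psi_1^*\sh Q)\xrightarrow{\theta_1}H^*_c(Y,\sh Q) \]
is the identity.
\end{lemma}
\begin{proof}
By proper base change, $\pr^*:H_c^*(Y,\sh Q)\to H_c^*(Y\times[0,1],\pr^*\sh Q)$ is an isomorphism. Restriction to any time is inverse to it, so the restrictions to times $0$ and $1$ agree. Apply both to $\theta\Psi^*\alpha$, for $\alpha\in H_c^*(Y,\sh Q)$.
\end{proof}

Call a homotopy $\Psi$ in $B'$ \emph{uphill} if $m$ is non-negative on the velocity of each path $s\mapsto\Psi(x,s)$. Parallel transport identifies $\Psi^*\sh E$ with $\pr^*\sh E$. By \eqref{SLOPE}, transport back along an uphill path does not increase norms. We therefore obtain maps
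\[ \theta:\Psi^*\sh E_{<r}\to\pr^*\sh E_{<r}, \]
compatible as $r$ varies.

\begin{lemma}\label{LOCAL}
If $P$ is one of the polytopes $P_{\sigma,m}$, then $H^q(P,\sh E_{<r})=0$ for $q>0$.
\end{lemma}
\begin{proof}
Choose a point $x_0\in P$ at which an affine primitive of $m$ is maximal. The straight-line contraction of $P$ to $x_0$ is uphill. By lemma \ref{HOMOTOPY}, the identity of $H^q(P,\sh E_{<r})$ factors through the cohomology of a point.
\end{proof}

\begin{lemma}\label{BAND}
The sheaf $\sh Q=\sh E_{<r}/\sh E_{<r/2}$ has $H^*_c(B',\sh Q)=0$.
\end{lemma}
\begin{proof}
Let $v$ be the vector field on $B'$ metrically dual to $m/|m|^2$. By lemma \ref{SHORT}, its length is at most $1/c$, so it has a complete flow $\phi_s$.

The homotopy $\Psi(x,s)=\phi_{s\log2}(x)$ is uphill. It moves points a bounded distance, and is therefore proper. Since $m(v)=1$, transport from $\Psi(x,1)$ back to $x$ halves all norms. Thus $\theta_1$ carries $\Psi_1^*\sh E_{<r}$ into $\sh E_{<r/2}$, and induces zero on $\sh Q$.

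By lemma \ref{HOMOTOPY}, the identity of $H_c^*(B',\sh Q)$ is zero.
\end{proof}

\subsection{End of the proof}

By lemma \ref{LOCAL}, the sheaf $\sh Q$ has no higher cohomology on any $P=P_{\sigma,m}$, and
\[ \sh Q(P)=\sh E_{<r}(P)/\sh E_{<r/2}(P). \]
All but finitely many terms of an element of $C'$ have norm less than $r/2$. Consequently
\[ C'_{<r}/C'_{<r/2}=\bigoplus_{\sigma,m}\sh Q(P_{\sigma,m}). \]
This is the finitely supported \v Cech complex of $\sh Q$ for a locally finite cover by compact sets with acyclic intersections. It computes $H_c^*(B',\sh Q)$, and so it is acyclic by lemma \ref{BAND}.

Now let $z_0\in C'_{<r}$ be a cocycle. We may write $z_0=db_0+z_1$, where $b_0\in C'_{<r}$ and $z_1$ is a cocycle in $C'_{<r/2}$. Repeating the argument gives
\[ z_j=db_j+z_{j+1},\qquad \|b_j\|,\|z_j\|<2^{-j}r. \]
The series $\sum_jb_j$ converges, and its coboundary is $z_0$. In degree zero every $b_j$ vanishes, and the same argument shows that $z_0=0$. This proves theorem \ref{VANISH}.\qed

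\subsection{Hodge theory, mirrors and moduli}

\begin{cor}\label{HODGE}
\begin{enumerate}
\item $H^q(X,\Omega^p_X)\cong H^q(B,\bigwedge^p\Lambda\otimes K)$, and the Hodge--de Rham spectral sequence of $X$ degenerates at $E_1$.
\item If $K$ has characteristic zero, there is an isomorphism of graded rings
\[ \bigoplus_{p,q}H^q\bigl(X,\textstyle\bigwedge^pT_X\bigr)\cong H^*(T^*B/\Lambda,K). \]
\item If $K$ has characteristic zero, the versal formal deformation of $X$ has smooth base, with tangent space $H^1(B,\Lambda^\vee\otimes K)$. It is obtained by varying the constants in the monomial glueing maps.
\end{enumerate}
\end{cor}
\begin{proof}
\emph{Degeneration.} Apply theorem \ref{VANISH} with $L=\bigwedge^p\Lambda$. Every class is represented by a \v Cech cocycle of logarithmic forms with constant coefficients. These forms are closed, so the cocycle is closed in the total \v Cech--de Rham complex. All differentials of the spectral sequence therefore vanish.

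\emph{The mirror.} The isomorphism of theorem \ref{VANISH} is multiplicative. It identifies the left-hand side with $\bigoplus H^q(B,\bigwedge^p\Lambda^\vee\otimes K)$, which is the $E_2$ page of the Leray spectral sequence of $T^*B/\Lambda\to B$.

Fibrewise multiplication by $2$ acts on the row indexed by $p$ as the scalar $2^p$. These scalars are distinct, so the sequence degenerates. The eigenspaces of the same operator split the Leray filtration, compatibly with products.

\emph{Deformations.} Choose \v Cech cocycles $\tau_1,\ldots,\tau_d$ representing a basis of $H^1(B,\Lambda^\vee\otimes K)$. Multiply the glueing maps on monomials of slope $m$ by
\[ \exp\Bigl(\sum_js_j\langle\tau_j,m\rangle\Bigr). \]
The cocycle condition is preserved, so we obtain a formal family over $K[\![s_1,\ldots,s_d]\!]$. Its Kodaira--Spencer map is the isomorphism of theorem \ref{VANISH} for $L=\Lambda^\vee$.

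By \cite{Sch}, the deformation functor has a hull $R$, which is a quotient of a power series ring in $d$ variables. The classifying map $R\to K[\![s_1,\ldots,s_d]\!]$ is an isomorphism on cotangent spaces, and hence surjective. A surjective endomorphism of a Noetherian ring is injective, so the classifying map is an isomorphism.
\end{proof}

\section{The boundary at infinity}\label{FROB}

The flow of lemma \ref{BAND} is less convenient when the collage has faces at infinity. There one can use the Frobenius maps of $\F_1$-geometry, at the cost of restricting the ground field.

Let $K=k(\!(t)\!)$, with $k$ any field. Let $\Delta$ be a collage in the sense of \cite{Mac}, covered by finitely many strongly convex $\Z$-rational polyhedra whose non-empty intersections $P_\sigma$ are again such polyhedra. The algebra $K\{P\}$ is defined as before, using only the slopes that are bounded above on $P$. Its monomials are $z^F$, for integral affine functions $F$, with $z^{F+1}=t^{-1}z^F$. Let $X$ be the resulting space over $K$.

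\begin{thm}
Suppose that $X$ is proper. For every local system $L$ of finite free $\Z$-modules on $\Delta(\R)$,
\[ H^q(X,\sh O_X\otimes L)\cong H^q(\Delta(\R),L\otimes K). \]
In particular, this computes the cohomology of the sheaves $\sh O_X\otimes\bigwedge^p\Lambda$ of logarithmic forms.
\end{thm}
\begin{proof}
As before, the \v Cech complex splits as $C_0\oplus C'$, and we must show that $C'$ is acyclic. Its cohomology is finite-dimensional by Kiehl's theorem \cite{Kie}. By the open mapping theorem, its coboundaries are therefore closed.

For $N\geq1$, let $\pi_N$ be the projector of $C'$ onto the series whose slopes are divisible by $N$. It commutes with the differential. Let $\iota:K\to K$ be the $k$-algebra map $t\mapsto t^N$, and define
\[ C'\otimes_{K,\iota}K\to\pi_NC',\qquad (a\,z^F\otimes\ell)\otimes b\mapsto\iota(a)\,b\,z^{NF}\otimes\ell. \]
This respects the relation $z^{F+1}=t^{-1}z^F$ and commutes with restriction to sub-polyhedra.

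It is bijective for three reasons: $NF$ is bounded above exactly when $F$ is; the map $az^F\mapsto\iota(a)z^{NF}$ raises norms to the $N$th power; and $1,t,\ldots,t^{N-1}$ is an orthogonal basis of $K$ over $\iota(K)$.

Thus the direct summand $H^q(\pi_NC')$ of $H^q(C')$ has the same finite dimension as the whole. It follows that $\pi_N$ acts as the identity on cohomology, so $u-\pi_Nu$ is a coboundary for every cocycle $u$.

A fixed non-zero slope is divisible by only finitely many integers, so $\pi_Nu\to0$ as $N\to\infty$. Since the coboundaries are closed, $u$ is a coboundary.
\end{proof}

\section{Over the complex numbers}\label{CPLX}

Return to a closed integral affine manifold $B$, and let $X_\epsilon=TB/\epsilon\Lambda^\vee$. It has local holomorphic co-ordinates $w=x+iy$, where $x$ is an affine chart on $B$ and $y$ is the corresponding fibre co-ordinate.

\begin{thm}
For all sufficiently small $\epsilon>0$,
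\[ H^q(X_\epsilon,\Omega^p)\cong H^q\bigl(B,\textstyle\bigwedge^p\Lambda\otimes\C\bigr), \]
and the Fr\"olicher spectral sequence of $X_\epsilon$ degenerates at $E_1$.
\end{thm}
\begin{proof}
Put $L=\bigwedge^p\Lambda\otimes\C$ and $\tau=2\pi/\epsilon$, and identify $d\bar w_j$ with $dx_j$. Expanding in the characters $e^{i\tau m(y)}$ writes a smooth $L$-valued $(0,q)$-form as a $q$-form on $B$ together with a $q$-form on $B'$. The latter decays rapidly in $|m|$, as do its derivatives. The operator $2\bar\partial$ acts as $d$ on the first component and as $d-\tau\,m\wedge$ on the second.

Use the $L^2$ product given by the metric on $B$, a Hermitian metric on $L$, and the invariant probability measure on the fibres. The two components are orthogonal, so both components of a harmonic form are harmonic.

On $B'$, put $D=d+d^*$ and $E=m\wedge+\iota_m$. Then $E^2=|m|^2$. The anticommutator $DE+ED$ is the sum of the Lie derivative along the vector field dual to $m$ and its adjoint, so it has order zero. The form $m$ is parallel for the flat connection and $B$ is compact. This anticommutator is therefore bounded pointwise by $A|m|$, for a constant $A$ independent of $\tau$. Hence
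\[ \|(D-\tau E)u\|^2\geq\int_{B'}\bigl(\tau^2|m|^2-A\tau|m|\bigr)|u|^2. \]
By lemma \ref{SHORT}, the weight in this integral is positive once $\tau>A/c$. The component of a harmonic form on $B'$ then vanishes, which proves the isomorphism.

Finally, a closed $L$-valued $q$-form $\sum_I\alpha_I\otimes dx^I$ on $B$ gives a closed form $\sum_I\alpha_I\wedge dw^I$ on $X_\epsilon$. It lies in the $p$th step of the Hodge filtration. Up to a non-zero constant, its component of type $(p,q)$ represents the corresponding Dolbeault class. Every class thus survives to $E_\infty$.
\end{proof}

\begin{thebibliography}{BTLM}

\bibitem[Ab]{Ab} M. Abouzaid, \emph{Homological mirror symmetry without correction}, J. Amer. Math. Soc. 34 (2021).

\bibitem[BTLM]{BTLM} A. Buch, J. F. Thomsen, N. Lauritzen and V. B. Mehta, \emph{The Frobenius morphism on a toric variety}, Tohoku Math. J. 49 (1997).

\bibitem[Car]{Car} Y. Carri\`ere, \emph{Autour de la conjecture de L. Markus sur les vari\'et\'es affines}, Invent. Math. 95 (1989).

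\bibitem[Cho]{Choi} S. Choi, \emph{Convex and concave decompositions of affine 3-manifolds}, arXiv:1411.1273.

\bibitem[DGH]{DGH} F. Diaf, B. Galiay and M. Hanounah, \emph{On divisible domains of the flat affine space with parallel volume}, arXiv:2611.19331.

\bibitem[FGH]{FGH} D. Fried, W. Goldman and M. Hirsch, \emph{Affine manifolds with nilpotent holonomy}, Comment. Math. Helv. 56 (1981).

\bibitem[Fre]{Fre} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[Fuj]{Fuj} O. Fujino, \emph{Multiplication maps and vanishing theorems for toric varieties}, arXiv:math/0610165.

\bibitem[Fuk]{Fuk} K. Fukaya, \emph{Multivalued Morse theory, asymptotic analysis and mirror symmetry}, Proc. Sympos. Pure Math. 73 (2005).

\bibitem[GS]{GS} M. Gross and B. Siebert, \emph{Mirror symmetry via logarithmic degeneration data, II}, J. Algebraic Geom. 19 (2010).

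\bibitem[Kie]{Kie} R. Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).

\bibitem[KS1]{KS1} M. Kontsevich and Y. Soibelman, \emph{Homological mirror symmetry and torus fibrations}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem[KS2]{KS2} M. Kontsevich and Y. Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, in The unity of mathematics, Birkh\"auser, 2006.

\bibitem[Mac]{Mac} A. W. Macpherson, \emph{Affine manifolds are rigid analytic spaces in characteristic one, II: Analytic geometry and overconvergence}, arXiv preprint, 2015.

\bibitem[Sch]{Sch} M. Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968).

\bibitem[Sta]{Sta} J. Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962).

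\bibitem[Wit]{Wit} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982).

\end{thebibliography}

\end{document}
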